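\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{On the concordance class of a closed braid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a braid is determined up to conjugacy by the topological concordance class of the link formed by its closure and its axis. In particular, closed braids that are concordant in the solid torus are isotopic.
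\end{abstract}

\maketitle

\section{Introduction}

The signature is among the oldest obstructions to concordance, and it is particularly effective for positive braids. Rudolph showed that it never vanishes on a nontrivial positive braid knot~\cite{Rudolph}. Stoimenow showed that it grows with the genus, so that a concordance class contains only finitely many such knots~\cite{Stoimenow}. Linear bounds followed~\cite{Feller,BDL}, leading to the inequality~$|\sigma|\ge \frac14 b_1+\frac12$ of Greene and Liechti~\cite{GL}. Examples below Feller's conjectured slope of~$\frac12$ were recently reported in~\cite{Stang}.
\smallskip

One expects that ``finitely many'' can be replaced by ``at most one''. Baker conjectured this for all fibred knots supporting the tight contact structure~\cite{Baker}. Building on work of Casson and Gordon~\cite{CG} and of Miyazaki~\cite{Miyazaki}, he deduced it from the slice-ribbon conjecture; see Agol and Ren~\cite{AR} for further results under that assumption. The difficulty is to recover a monodromy from a concordance that has no ribbon structure.
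\smallskip

We do this for closed braids together with their axes. For a braid~$\beta$, let~$L(\beta)\subset S^3$ be the oriented link formed by the closure of~$\beta$ and the braid axis.

\begin{thm}
\label{main_thm}
If there is a locally flat concordance from~$L(\beta_0)$ to~$L(\beta_1)$ that joins the two axes, then the braids~$\beta_0$ and~$\beta_1$ are conjugate.
\end{thm}

No positivity, hyperbolicity or ribbon assumption is needed, and there is no condition on the Alexander polynomial. The closest earlier result we know of is due to Daniels, who proved that~$L(\beta)$ is minimal under ribbon concordance~\cite{Daniels}. If~$\beta\in B_n$ is positive, then~$L(\beta)$ is the closure of the positive braid~$\beta\sigma_n\cdots\sigma_1\sigma_1\cdots\sigma_n$. Theorem~\ref{main_thm} thus establishes the analogue of Baker's conjecture for these positive braid links, with the axis marked. It does not settle his conjecture for knots.
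\smallskip

The proof takes place in the~$\ell^2$-homology of a large cover of the concordance exterior. A definiteness property of the intersection form of a punctured disc shows that the concordance intertwines the actions of the two braids there. The main step is to show that such an intertwiner forces the pseudo-Anosov pieces of the braids to have conjugate fundamental groups. This resembles Mackey's criterion for induced representations~\cite{Mackey}, except that our representations are not unitary and the intertwiner may be unbounded.
\smallskip

By Stallings's theorem~\cite{Stallings}, the braid group embeds in the concordance group of string links, where strands may be permuted. Conjugate elements of that group have concordant closures in the solid torus, and a concordance in the solid torus extends by a product annulus along the axis. We obtain the following.

\begin{cor}
Braids whose closures are concordant in the solid torus are conjugate. In particular, braids that are conjugate in the string link concordance group are conjugate in the braid group.
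\end{cor}

A second application concerns periodic knots. Suppose that the closure of~$\beta^p$ is a knot, where~$p\ge2$. It is invariant under a rotation~$r$ of order~$p$ about the axis. By the Riemann--Hurwitz formula, the group generated by~$r\times\mathrm{id}$ acts freely on any invariant concordance between two such knots. The concordance therefore misses the fixed annulus and descends to the quotient.

\begin{cor}
If the closures of~$\beta_0^p$ and~$\beta_1^p$ are knots joined by a concordance invariant under~$r\times\mathrm{id}$, then~$\beta_0$ and~$\beta_1$ are conjugate, and the knots are isotopic.
\end{cor}

\emph{Organisation}. Section~\ref{s: background} collects what we need about braids, group rings and~$\ell^2$-homology. In Section~\ref{s: rigidity}, we prove a rigidity statement for subspaces invariant under pseudo-Anosov maps. In Section~\ref{s: proof}, we extract such a subspace from a concordance and deduce Theorem~\ref{main_thm}. Section~\ref{s: discussion} explains where the axis is used.

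\section{Background}
\label{s: background}

\subsection{Curves and pieces}
\label{ss pieces}
We regard~$\beta\in B_n$ as a mapping class of a disc~$D$ with~$n$ holes, fixing the outer boundary, and we ignore twists about single holes. The exterior of~$L(\beta)$ is the mapping torus of~$\beta$. The class of its fibration is the linking number with the axis.

The \emph{curves} of~$\beta$ are the circles of its canonical reduction system~\cite[Chapter~13]{FM} together with the boundary circles of~$D$. They cut~$D$ into \emph{pieces}, each a disc with at least two holes. If~$k$ is sufficiently divisible, then~$\beta^k$ preserves every curve and every piece, and its restriction to a piece is isotopic to the identity or to a pseudo-Anosov map. We call the piece \emph{periodic} or \emph{pseudo-Anosov} accordingly. Along a curve between two periodic pieces,~$\beta^k$ performs a nonzero power of a Dehn twist. Passing to powers loses nothing, by a theorem of Gonz\'alez-Meneses~\cite{GM}.

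\begin{thm}
\label{root_thm}
If~$\beta_0^k$ and~$\beta_1^k$ are conjugate for some~$k\neq0$, then so are~$\beta_0$ and~$\beta_1$.
\end{thm}

We give the interior of each piece~$S$ a complete hyperbolic metric of finite area, and call the parabolic fixed points of~$\pi_1(S)$ \emph{cusps}. The only nontrivial conjugacy classes that are periodic under a pseudo-Anosov map are the peripheral ones.

\begin{lem}
\label{subgroup_lem}
A finitely generated subgroup of~$\pi_1(S)$ whose conjugacy class is preserved by a pseudo-Anosov map has finite index or fixes a cusp.
\end{lem}

\begin{proof}
Otherwise the convex core of the corresponding cover has a finite nonempty set of closed boundary geodesics, or is a closed geodesic. A lift of the map permutes their homotopy classes. This gives a periodic class that is not peripheral.
\end{proof}

\subsection{Group rings}
A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. The rational group ring of such a group~$N$ is an Ore domain, with a skew field of fractions~$\cK(N)$. A finite free chain complex over~$\Q N$ that is acyclic with coefficients in~$\Q$ is acyclic with coefficients in~$\cK(N)$~\cite[Section~2]{COT}.

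Let~$Q$ be a countable group with a descending chain of normal subgroups, with trivial intersection and PTFA quotients~$Q_j$. We refer to~\cite{Lueck} for von Neumann traces and dimensions, the Fuglede--Kadison determinant, and the algebra~$\cU(Q)\supset\ell^2(Q)$ of affiliated operators. Let~$\cD(Q)\subset\cU(Q)$ be the rational closure of~$\Q Q$. It consists of the entries of the inverses of those matrices over~$\Q Q$ that are invertible over~$\cU(Q)$. The following facts are due to Linnell, L\"uck and Schick.

\begin{thm}
\label{ring_thm}
For such a group~$Q$, the following hold.
\begin{enumerate}
\item[(i)] $\cD(Q)$ is a skew field closed under adjoints.
\item[(ii)] The rank over~$\cD(Q)$ of a matrix over~$\Q Q$ equals its von Neumann rank, and equals its rank over~$\cK(Q_j)$ for all large~$j$.
\item[(iii)] Invertible matrices over~$\cD(Q)$ have finite, nonzero determinant.
\item[(iv)] For~$N\le Q$, elements of distinct cosets~$Ng$ are left linearly independent over~$\cD(N)$.
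\end{enumerate}
\end{thm}

Parts~(i) and~(ii) follow from the approximation theorem of~\cite{Schick}; see~\cite[Chapters~10 and~13]{Lueck}. By~\cite{Schick}, a matrix over~$\Z Q$ that is invertible over~$\cU(Q)$ has determinant at least one. Hence~$\cD(Q)$ lies in the algebra of operators~$x$ with~$\tr\log(1+|x|)<\infty$, on which the determinant is finite and multiplicative~\cite{HS}. This gives~(iii). For~(iv), clear denominators and use the orthogonality of the spaces~$\ell^2(Ng)$.

\subsection{The \texorpdfstring{$\ell^2$}{l2}-homology of a piece}
Lift an ideal triangulation of~$S$ to the universal cover. Its edges form a connected, locally infinite graph whose vertices are the cusps. A \emph{ball} always means a ball in this graph. Orient the edges equivariantly. Let~$\cH(S)$ be the Hilbert space of complex functions~$f$ on the cusps, modulo constants, with
\[
\|f\|^2=\sum_e|df(e)|^2<\infty,
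\]
where~$df(e)$ is the difference of the values of~$f$ at the ends of~$e$. Reading~$df$ as a flow along the dual tree identifies~$\cH(S)$ with the space of~$\ell^2$-cycles of that tree. Thus~$\cH(S)$ is the first~$\ell^2$-homology of~$S$. A lift of an orientation-preserving homeomorphism of~$S$ permutes the cusps and acts boundedly on~$\cH(S)$.

\begin{lem}
\label{contraction_lem}
Let~$\phi$ be a lift of a pseudo-Anosov map. There is~$c>0$ such that, for all large~$m$, we have~$\|\phi^mf\|\le e^{-cm}\|f\|$ on a closed~$\pi_1(S)$-invariant subspace of~$\cH(S)$ of dimension at least~$c$.
\end{lem}

\begin{proof}
Induce~$\cH(S)$ up to the fundamental group of the mapping torus. On the resulting module~$\bigoplus_{\Z}\cH(S)$, the map~$\phi^{-1}$ defines an operator~$u$ that shifts the summands. We claim that
\[
\log\det(1-u)=v:=\frac{\mathrm{vol}}{6\pi}>0,
\]
where~$\mathrm{vol}$ is the hyperbolic volume of the mapping torus. Indeed, its~$L^2$-torsion is~$-v$ by the theorem of L\"uck and Schick~\cite{LS}. Its chain complex is the mapping cone of~$1-u$ on the induced complex~$C_1\to C_0$ of the dual tree. Thus~$v$ is the difference of the values of~$\log\det(1-u)$ on~$C_1$ and on~$C_0$. The boundary map has dense image and positive determinant on the complement of its kernel, so this difference is the value on the kernel.

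The operator~$u$ is unitarily conjugate to~$\zeta u$ whenever~$|\zeta|=1$. Factoring~$1-u^m$, we get
\[
mv=\log\det(1-u^m)\le\tfrac12\tr\log\left(2+2|\phi^{-m}|^2\right).
\]
Since~$\log\|\phi^{-m}\|=O(m)$, there is~$c>0$ such that the spectral subspace of~$|\phi^{-m}|$ for~$[e^{cm},\infty)$ has dimension at least~$c$ for large~$m$. Its image under~$\phi^{-m}$ is the required subspace.
\end{proof}

\section{Rigidity of invariant subspaces}
\label{s: rigidity}

In this section,~$G=Q\rtimes\langle t\rangle$ is a countable group. We are given two finite families of pieces~$S$, each with a mapping class. The fundamental group~$\Gamma_S=\pi_1(S)\rtimes\Z$ of each mapping torus is embedded in~$G$, compatibly with the projections to~$\Z$.

A \emph{sheet} of type~$S$ is an element~$s$ of~$G/\Gamma_S$, which we regard as a copy of the universal cover of~$S$. Let~$\Gamma_s$ and~$F_s$ be its stabilisers in~$G$ and in~$Q$. Triangulate the sheets~$Q$-equivariantly, and let~$\cH_s$ be the copy of~$\cH(S)$ carried by~$s$. Set
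\[
\cH=\bigoplus_s\cH_s=\cH_0\oplus\cH_1,
\]
where the last two summands correspond to the two families. The group~$G$ acts on~$\cH$ by bounded operators, and~$Q$ acts unitarily.

\begin{prop}
\label{rigidity_prop}
Let~$\cL\subset\cH$ be a closed~$G$-invariant subspace. Suppose that both projections~$\cL\to\cH_i$ are injective, have dense image and have positive determinant. Then for every sheet~$s$ of pseudo-Anosov type there is a sheet~$s'\neq s$ such that~$\Gamma_s\cap\Gamma_{s'}$ is not contained in~$Q$ and~$F_s\cap F_{s'}$ fixes no cusp of~$s$.
\end{prop}

We shall choose an inner product for which the reflection in~$\cL$ has small diagonal blocks and almost commutes with certain operators~$V_\theta$ built from powers of~$t$. If the conclusion failed, this would contradict the decay estimate for~$V_\theta$ that we prove first.

\subsection{A decay estimate}
An inner product~$\tau$ on~$\cH$ is \emph{local} if
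\[
\tau(f,f')=\sum_{e,e'}b(e,e')\,df(e)\,\overline{df'(e')},
\]
where~$b$ is a~$Q$-invariant Hermitian matrix, bounded below by a positive constant as an operator, whose entries vanish unless~$e$ and~$e'$ lie in the same sheet at bounded distance in its dual tree. Fix such a~$\tau$, and take adjoints with respect to it. The \emph{edge vector} of an edge~$e$ of~$s$ is the vector~$a\in\cH_s$ with~$\tau(f,a)=df(e)$ for all~$f$. For~$m\in\Z$ and~$\theta>0$, put
\[
T=t^m,\qquad V_\theta=\sqrt\theta\;T\,(1+\theta\,T^*T)^{-1}.
\]
The operator~$V_\theta$ has norm at most one and maps~$\cH_s$ to~$\cH_{t^ms}$.

\begin{lem}
\label{decay_lem}
Let~$a\in\cH_s$ be an edge vector and let~$R>0$. There are~$C,\kappa>0$ such that, for all~$m$, all~$\theta\ge1$ and every ball~$\mathbf{B}$ of radius~$R$ in~$t^ms$,
\[
\sum_{e\subset\mathbf{B}}|d(V_\theta a)(e)|^2\le C\theta^{-\kappa}.
\]
\end{lem}

\begin{proof}
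We use truncation and the hole-filling technique of elliptic regularity~\cite{Widman}. Constants denoted by~$C$ do not depend on~$m$,~$\theta$ or~$\mathbf{B}$. Let~$e_0$ be the edge of~$a$, and put
\[
f=(1+\theta T^*T)^{-1}a,\qquad \mathcal{E}(h,h')=\tau(h,h')+\theta\,\tau(Th,Th').
\]
Then~$\mathcal{E}(f,h)=\overline{dh(e_0)}$ for all~$h\in\cH_s$, and~$\mathcal{E}(f,f)\le C$. Using~$T$, we pull back the triangulation of~$t^ms$ and the ball~$\mathbf{B}$ to~$s$. The cusps of~$s$ are now the vertices of two triangulations. Normalise~$f$ to vanish at the centre of~$\mathbf{B}$.

A \emph{patch} is the union of the triangles within a fixed dual distance of a given triangle, in either triangulation. Patches of the first triangulation have weight~$1$, and those of the second have weight~$\theta$. Since~$\tau$ is local, we can fix the distance so that~$\mathcal{E}$ is a weighted sum, over all patches, of uniformly bounded forms in the differences along the edges of the patch. For a patch~$\Pi$, let~$w_\Pi$ be its weight times~$\sum_{e\subset\Pi}|df(e)|^2$, and let~$M_\Pi$ be the maximum of~$|f|$ on its vertices. Set
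\[
w(\rho)=\sum_{M_\Pi\le\rho}w_\Pi\le C.
\]

Choose a Lipschitz map~$\chi\colon\mathbb{C}\to\mathbb{C}$ with~$\chi(z)=z$ for~$|z|\le1$ and~$\chi(z)=0$ for~$|z|\ge2$. Put~$h=\rho\,\chi(f/\rho)\in\cH_s$. On patches with~$M_\Pi\le\rho$ we have~$h=f$. Therefore
\[
w(\rho)\le C\,\mathcal{E}(h,h)\le C\rho+C\,|\mathcal{E}(f-h,h)|,
\]
and only patches with~$M_\Pi>\rho$ contribute to the last term. On such a patch,
\[
\max|dh|\le C\frac{\rho}{M_\Pi}\max|df|.
\]
For~$M_\Pi\le4\rho$, this is the Lipschitz property. For~$M_\Pi>4\rho$, either~$h$ vanishes on~$\Pi$, or~$f$ varies by at least~$M_\Pi/2$ on~$\Pi$ while~$|h|\le C\rho$. We conclude that
\begin{equation}
\label{e: hole}
\frac{w(\rho)}{\rho}\le C\Big(1+\sum_{M_\Pi>\rho}\frac{w_\Pi}{M_\Pi}\Big).
\end{equation}

Let~$J(\rho)=1+\int_\rho^\infty w(x)x^{-2}\,dx$. The bracket in~\eqref{e: hole} equals~$J(\rho)-w(\rho)/\rho$. With~$\gamma=C/(1+C)<1$, it follows that
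\[
-\rho J'(\rho)=w(\rho)/\rho\le\gamma J(\rho)
\]
almost everywhere. Thus~$J(\rho)\le J(1)\rho^{-\gamma}$ for~$\rho\le1$, and~$w(\rho)\le C\rho^{1-\gamma}$ for all~$\rho$.

Finally,~$|df|\le C\theta^{-1/2}$ on every edge of the second triangulation. So every patch of the second triangulation that contains an edge of~$\mathbf{B}$ has~$M_\Pi\le C\theta^{-1/2}$. The sum in the statement is therefore at most~$w(C\theta^{-1/2})$, and we may take~$\kappa=(1-\gamma)/2$.
\end{proof}

\subsection{Choosing the inner product}
Let~$\cM$ be the algebra of bounded operators on~$\cH$ that commute with~$Q$, and let~$\tr$ be its von Neumann trace. Conjugation by~$t$ preserves both. Let~$\cM_0\subset\cM$ consist of the operators that preserve every~$\cH_s$, and let~$\E\colon\cM\to\cM_0$ take the block diagonal part. Given a local inner product, we write~$\|X\|_2^2=\tr(X^*X)$ for~$X\in t^m\cM$.

\begin{lem}
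\label{balance_lem}
Let~$\cL$ be as in Proposition~\ref{rigidity_prop} and let~$\epsilon>0$. There is a local inner product for which the orthogonal reflection~$\xi$ in~$\cL$ satisfies
\[
\|\E\xi\|_2^2\le C\epsilon\qquad\text{and}\qquad\int_0^\infty\|\xi V_\theta-V_\theta\xi\|_2^2\,\frac{d\theta}{\theta}\le C\epsilon\quad\text{for all }m.
\]
Here~$C$ is an absolute constant.
\end{lem}

\begin{proof}
We almost minimise a functional of Kempf--Ness type~\cite{KN}. A positive invertible~$b=b_0\oplus b_1\in\cM_0$ defines an inner product~$\tau=\langle b\,\cdot,\cdot\rangle$. With~$\iota\colon\cL\to\cH$ the inclusion, set
\[
\Phi(\tau)=\log\det(\iota^*b\iota)-\tfrac12\log\det b.
\]
If~$\iota_i\colon\cL\to\cH_i$ are the projections, then~$\iota^*b\iota\ge\iota_i^*b_i\iota_i$ for~$i=0,1$. Averaging the resulting two inequalities for~$\log\det$ gives
\[
\Phi\ge\log\det\iota_0+\log\det\iota_1>-\infty.
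\]
By multiplicativity of the determinant, a difference~$\Phi(\tau')-\Phi(\tau)$ does not depend on the reference inner product~$\langle\cdot,\cdot\rangle$. It is thus unchanged when~$\tau$ and~$\tau'$ are both pulled back by~$t$. Hence~$\Phi(t^*\tau)-\Phi(\tau)$ is a constant. Iterating~$t$ and~$t^{-1}$, the lower bound shows that this constant is zero.

By Kaplansky's density theorem, every~$b$ is a strong limit of operators that define local inner products and are uniformly bounded above and below. The functional~$\Phi$ is continuous under such limits. So we may choose a local~$\tau$ with~$\Phi(\tau)\le\inf\Phi+\epsilon$. We make it the reference inner product from now on.

For self-adjoint~$Z\in\cM_0$, let~$\psi(r)$ be the value of~$\Phi$ at~$b=e^{rZ}$. Then~$\psi(0)=0$ and~$\psi\ge-\epsilon$. Let
\[
P_r=e^{rZ/2}\iota\,(\iota^*e^{rZ}\iota)^{-1}\iota^*e^{rZ/2}
\]
be the orthogonal projection onto~$e^{rZ/2}\cL$, so that~$\xi=2P_0-1$. Direct computation gives
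\begin{equation}
\label{e: derivatives}
\psi'(r)=\tr\big((P_r-\tfrac12)Z\big),\qquad\psi''(r)=\tfrac12\|[P_r,Z]\|_2^2\le\tfrac12\|Z\|_2^2,
\end{equation}
and, using~$-\log x\ge1-x$,
\begin{equation}
\label{e: angle}
\psi(r)-2\psi(r/2)=-\log\det(\iota^*P_r\iota)\ge\tfrac12\|P_0-P_r\|_2^2.
\end{equation}

First take~$Z=-\frac12\E\xi$. By~\eqref{e: derivatives}, we have~$-\epsilon\le\psi(1)\le-\frac34\|Z\|_2^2$. This is the first assertion.

Next take~$Z=\log T^*T$, and write~$T=Ue^{Z/2}$ with~$U$ unitary. The invariance of~$\Phi$ gives~$\psi(1)=0$, so~$-\epsilon\le\psi\le0$ on~$[0,1]$ by convexity. Consequently~$\psi''(r)\le32\epsilon$ for some~$r\in[\frac14,\frac12]$. The invariance of~$\cL$ gives~$P_1=U^*P_0U$. By~\eqref{e: derivatives} and~\eqref{e: angle}, the three quantities
\begin{equation}
\label{e: three}
\|U^*P_0U-P_0\|_2^2,\qquad\|P_0-P_r\|_2^2,\qquad\|[P_r,Z]\|_2^2
\end{equation}
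are at most~$64\epsilon$.

Let~$k(x)=1/(2\cosh(x/2))$ and~$k_\theta=k(Z+\log\theta)$. Then~$V_\theta=Uk_\theta$, and
\[
P_0V_\theta-V_\theta P_0=U\big((U^*P_0U-P_0)k_\theta+[P_0-P_r,k_\theta]+[P_r,k_\theta]\big).
\]
We have~$\int k^2=1$ and~$\int|k(x+y)-k(x'+y)|^2dy\le C|x-x'|^2$. Apply the spectral theorem to the commuting operators of left and right multiplication by~$Z$. It shows that the integrals of the squared norms of the three terms are bounded by constant multiples of the three quantities in~\eqref{e: three}.
\end{proof}

\subsection{Proof of Proposition~\ref{rigidity_prop}}
Suppose that the conclusion fails for one, and hence every, sheet of a pseudo-Anosov type~$S$. Let~$p$ be the projection onto the sum of the~$\cH_s$ of type~$S$. Given a small~$\epsilon>0$, choose~$\tau$ as in Lemma~\ref{balance_lem}. For~$M\ge1$ and~$X,X'\in\cM$, set
\[
I(X',X)=\int_M^\infty\tr\big(pX'V_\theta XV_\theta^*\big)\,\frac{d\theta}{\theta}.
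\]
Both~$V_\theta^*V_\theta$ and~$V_\theta V_\theta^*$ have integral~$1$ over~$(0,\infty)$ with respect to~$d\theta/\theta$. So the Cauchy--Schwarz inequality gives
\begin{equation}
\label{e: bounded}
|I(X',X)|\le\|X'\|_2\|X\|_2.
\end{equation}
In the same way, Lemma~\ref{balance_lem} and~$\xi^2=1$ give
\[
I(\xi,\xi)=\tr\big(p(1+MT^*T)^{-1}\big)+O(\sqrt\epsilon).
\]
Here and below, the constants in~$O(\sqrt\epsilon)$ depend only on~$\dim\cH$. Since~$\tau$ is equivalent to the original inner product, Lemma~\ref{contraction_lem} yields
\begin{equation}
\label{e: large}
\liminf_{m\to\infty}|I(\xi,\xi)|\ge c-O(\sqrt\epsilon),
\end{equation}
where~$c>0$ depends neither on~$\epsilon$ nor on~$M$.
\smallskip

For edge vectors~$a$ and~$b$, define~$\eta_{a,b}=\sum_{g\in Q}\tau(\cdot,ga)\,gb\in\cM$. We have~$\tr(X\eta_{a,b})=\tau(Xb,a)$, so these operators span a~$\|\cdot\|_2$-dense subspace of~$\cM$. Those for which~$a$ and~$b$ lie in different sheets span a dense subspace of~$\ker\E$. By Lemma~\ref{balance_lem}, a finite linear combination~$\eta$ of the latter satisfies~$\|\xi-\eta\|_2=O(\sqrt\epsilon)$.

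Consider two of its terms,~$\eta_{a,b}$ and~$\eta_{a',b'}$. Let~$s$ and~$s'$ be the sheets of~$b'$ and~$a'$. If~$s$ is not of type~$S$, then~$p\eta_{a',b'}=0$. Otherwise,
\begin{equation}
\label{e: terms}
\tr\big(p\,\eta_{a',b'}V_\theta\,\eta_{a,b}V_\theta^*\big)=\sum_{g\in Q}\overline{\tau(V_\theta a,gb')}\;\tau(V_\theta b,ga').
\end{equation}
An element~$g$ contributes only if~$t^{-m}g$ carries~$(s,s')$ to the pair of sheets of~$(a,b)$. Suppose such elements exist for infinitely many~$m$. Then~$\Gamma_s\cap\Gamma_{s'}$ is not contained in~$Q$, so~$E=F_s\cap F_{s'}$ fixes a cusp of~$s$ by assumption. For each~$m$, the contributing elements lie in a single coset of~$E$. The edges of the corresponding vectors~$gb'$ are therefore distinct and lie in a ball whose radius does not depend on~$m$. By Lemma~\ref{decay_lem},
\[
\sum_g|\tau(V_\theta a,gb')|^2\le C\theta^{-\kappa},
\]
where~$g$ runs over that coset. Since~$\sum_g|\tau(V_\theta b,ga')|^2$ is uniformly bounded,~\eqref{e: terms} is at most~$C\theta^{-\kappa/2}$ in absolute value. If instead such elements exist for only finitely many~$m$, then~\eqref{e: terms} vanishes for large~$m$.

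Summing over the terms of~$\eta$, integrating, and using~\eqref{e: bounded}, we find~$C',\kappa'>0$ independent of~$M$ with
\[
\limsup_{m\to\infty}|I(\xi,\xi)|\le C'M^{-\kappa'}+O(\sqrt\epsilon).
\]
Letting first~$M\to\infty$ and then~$\epsilon\to0$ contradicts~\eqref{e: large}.\qed

\section{Proof of Theorem~\ref{main_thm}}
\label{s: proof}

\subsection{Preliminaries}
Linking numbers are concordance invariants, so the two braids have the same number~$n$ of strands. We may assume~$n\ge2$. Fix an exponent~$k$ as in Section~\ref{ss pieces} that works for both braids.

Let~$W$ be the exterior of the concordance, and let~$X_i$ be the exterior of~$L(\beta_i)$, with fibre~$D_i$. We use~\cite{FQ} for normal bundles and transversality. We have~$H_*(W,X_i;\Z)=0$. Let~$\mu$ be the meridian of the axis, and let~$\pi\le\pi_1(W)$ be the kernel of the linking number with the annulus joining the axes. Thus~$\pi_1(W)=\pi\rtimes\langle\mu\rangle$. Put~$t=\mu^k$.

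On~$\partial W$, this linking number is the class of a fibration. Its fibre~$\Sigma$ is a closed surface of genus~$n$, made of~$D_0$ and~$-D_1$ joined by~$n+1$ annuli. We use these annuli to label the holes of both discs by~$1,\dots,n$. The two braids then induce the same permutation~$\varsigma$, and loops around holes with the same label are conjugate in~$\pi$. By transversality,~$\Sigma$ bounds a compact oriented three-manifold~$Y\subset W$ whose fundamental group maps to~$\pi$.

Let~$H$ be the image of~$\pi$ in~$H_1(\pi;\Q)/(t-1)$. It is a finitely generated free abelian group. For~$B\subset\{1,\dots,n\}$, let~$y_B\in H$ be the sum of the classes of the loops around the holes in~$B$. We call a nonempty set~$B$ a \emph{block} if each~$\varsigma^jB$ is equal to~$B$ or disjoint from it. Every curve of either braid encloses a block~$B$, and its class is~$y_B$.

\begin{lem}
\label{block_lem}
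The classes~$y_B$ of distinct blocks are nonzero and pairwise nonproportional.
\end{lem}

\begin{proof}
Let~$O$ be a cycle of~$\varsigma$, let~$q$ be~$1$ or a prime power dividing~$|O|$, and let~$O'\subset O$ be an orbit of~$\varsigma^q$. Since~$q$ is a prime power, the~$q$-fold cyclic cover of~$(W,X_0)$ is acyclic modulo the prime, and hence over~$\Q$. So the linking number with the component~$O'$ of the closure of~$\beta_0^q$ extends rationally over this cover. As~$q$ divides~$k$, we obtain a homomorphism~$H\to\Q$ with~$y_B\mapsto|B\cap O'|$.

It follows that~$y_B\neq0$ and that the line through~$y_B$ determines which of the sets~$O'$ meet~$B$. If a block~$B$ meets~$O$, then~$B\cap O$ is one orbit of~$\varsigma^w$ for a divisor~$w$ of~$|O|$. By the Chinese remainder theorem, it is the intersection of the sets~$O'$ that contain it. So the line determines~$B$.
\end{proof}

\subsection{A definite form and a quotient group}
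We use the torsion-free derived series of Cochran and Harvey~\cite{CH}, starting from~$Q_1=H$. Given a PTFA quotient~$Q_j=\pi/\pi^{(j)}$, write~$\cK_j=\cK(Q_j)$ and let~$\pi^{(j+1)}$ be the kernel of
\[
\pi^{(j)}\longrightarrow\cK_j\otimes_{\Z Q_j}H_1(\pi^{(j)})=H_1(\pi;\cK_j).
\]
These subgroups are normal in~$\pi_1(W)$, and the groups~$Q_j$ and~$Q_j\rtimes\langle\mu\rangle$ are PTFA. Set
\[
Q=\pi\big/\textstyle\bigcap_j\pi^{(j)},\qquad G=Q\rtimes\langle t\rangle,\qquad\cD=\cD(Q).
\]
By construction,~$H_1(Q;\cK_j)=H_1(\pi;\cK_j)$. We write~$I_N\subset\Q N$ for the augmentation ideal of a group~$N$.

\begin{lem}
\label{nilpotent_lem}
Every finitely generated subgroup~$N$ of~$Q_j$ is residually torsion-free nilpotent, and~$\bigcap_dI_N^d=0$.
\end{lem}

\begin{proof}
The first assertion implies the second, by a theorem of Jennings~\cite{Jennings}. It is clear for~$j=1$. The map~$g\mapsto(1\otimes(g-1),g)$ embeds~$Q_{j+1}$ in~$(\cK_j\otimes_{\Q\pi}I_\pi)\rtimes Q_j$. So a finitely generated subgroup of~$Q_{j+1}$ with image~$N$ in~$Q_j$ embeds in~$A\rtimes N$ for a finitely generated torsion-free~$\Q N$-module~$A$. By the Ore condition,~$A$ embeds in some~$(\Q N)^r$. By induction,~$(\Q N)^r\rtimes N$ is residually torsion-free nilpotent: reduce the module modulo~$I_N^d$ and the group modulo the~$d$-th term of its rational lower central series.
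\end{proof}

The next lemma is a noncommutative version of the definiteness of Squier's form~\cite{Squier} near the trivial character.

\begin{lem}
\label{definite_lem}
Every nonzero class in~$H_1(D_i;\cK_j)$ has nonzero equivariant self-intersection.
\end{lem}

\begin{proof}
Let~$x_1,\dots,x_n$ be the standard lassos around the holes, based on the outer boundary. After clearing denominators, the class is a nonzero cycle~$\sum a_l\tilde x_l$, where~$\tilde x_l$ is a lift of~$x_l$. We may assume that~$a_l\in\Q N$ for a finitely generated~$N\le Q_j$ containing all the~$x_l$.

Take a second set of lassos based at a nearby boundary point. The self-intersection is~$\sum a_l\Omega_{ll'}\overline{a_{l'}}$, where~$\Omega_{ll'}$ is the equivariant intersection of the~$l$-th lasso of the first set with the~$l'$-th of the second. For~$l\neq l'$, the tails are disjoint or cross once. So~$\Omega_{ll'}$ is zero or, up to units,~$(1-x_l)(1-x_{l'}^{-1})$, and it lies in~$I_N^2$. Two lassos around the same hole meet twice, in a configuration that is the same for all holes. Thus~$\Omega_{ll}\equiv\pm(x_l-1)$ modulo~$I_N^2$, with a sign independent of~$l$.

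By Quillen's theorem~\cite{Quillen}, the graded ring~$\bigoplus I_N^d/I_N^{d+1}$ is the enveloping algebra of the graded rational Lie algebra~$\mathfrak{n}$ of~$N$. By Lemma~\ref{nilpotent_lem}, there is a largest~$d$ with all~$a_l\in I_N^d$. Let~$u_l$ be the class of~$a_l$ in degree~$d$, and let~$z_l\in\mathfrak{n}$ be the class of~$x_l-1$. The class of the self-intersection in degree~$2d+1$ is~$\pm\sum u_lz_l\overline{u_l}$, where the involution acts by~$-1$ on~$\mathfrak{n}$.

Now use the Poincar\'e--Birkhoff--Witt filtration. Let~$s_l$ be the symbol of~$u_l$ in the highest degree that occurs among the~$u_l$. Up to sign, the corresponding symbol of our sum is the polynomial function~$\sum z_ls_l^2$ on the dual of~$\mathfrak{n}$. The open set on which all~$z_l$ are positive contains the linking number with the closed braid, so it is nonempty. On this set the terms are nonnegative, and they do not all vanish identically. Hence the sum is nonzero.
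\end{proof}

\begin{prop}
\label{graph_prop}
The maps~$\pi_1(D_i)\to Q$ are injective. With coefficients in any~$\cK_j$ or in~$\cD$, the maps~$H_1(D_0)\to H_1(Q)$ and~$H_1(D_1)\to H_1(Q)$ are injective and have the same image. Over~$\cK_j$, the resulting isomorphism~$H_1(D_0)\to H_1(D_1)$ preserves the intersection forms.
\end{prop}

\begin{proof}
We first use Milnor's duality argument with higher-order coefficients, as in~\cite{COT}. Take coefficients in the skew Laurent ring~$\cK_j[\mu^{\pm1}]$, a principal ideal domain. The modules~$H_*(W,X_0)$ are torsion because the pair is acyclic over~$\Q$, and~$H_*(X_0)$ is torsion because~$X_0$ fibres. So the dimensions~$h_r=\dim_{\cK_j}H_r(W)$ are finite. Duality and universal coefficients give~$\dim_{\cK_j}H_r(W,\partial W)=h_{3-r}$. Moreover,~$H_*(\partial W)=H_*(\Sigma;\cK_j)$ is concentrated in degree one. The exact sequence of the pair now shows that both the kernel~$\Lambda$ and the image of
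\[
H_1(\Sigma;\cK_j)\longrightarrow H_1(W)=H_1(Q;\cK_j)
\]
have dimension~$h_1-h_2$. Thus~$\dim\Lambda=n-1$. The kernel of the map to~$H_1(Y;\cK_j)$ is Lagrangian by duality in~$Y$. It is contained in~$\Lambda$, so it equals~$\Lambda$.

The boundary circles of the~$D_i$ are nontrivial in~$H$, so~$H_1(\Sigma;\cK_j)$ is the orthogonal sum of~$H_1(D_0;\cK_j)$ and~$H_1(-D_1;\cK_j)$. By Lemma~\ref{definite_lem},~$\Lambda$ meets both summands trivially. It is therefore the graph of an isometry, which proves the assertions over~$\cK_j$.

Let~$R_j$ be the kernel of~$\pi_1(D_i)\to Q_j$. Since~$D_i$ retracts to a graph,~$H_1(R_j)$ embeds in~$H_1(D_i;\cK_j)$, and hence in~$H_1(\pi;\cK_j)$. Thus~$R_{j+1}=[R_j,R_j]$, and the~$R_j$ have trivial intersection.

Finally, the dimension of the kernel of a map on homology between finite complexes is determined by the ranks of finitely many matrices. Apply Theorem~\ref{ring_thm}(ii) to the finite subcomplexes of a classifying space of~$Q$. It shows that each~$H_1(D_i;\cD)$ injects into~$H_1(Q;\cD)$. Applied to~$Y$, it shows that the kernel on their sum has dimension at least~$n-1$. So the images agree.
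\end{proof}

\subsection{The pseudo-Anosov pieces}
By Proposition~\ref{graph_prop}, the pieces of the two braids, with the restrictions of~$\beta_0^k$ and~$\beta_1^k$, place us in the setting of Section~\ref{s: rigidity}. All curves are nontrivial in~$H$. So with coefficients in~$\cD$ or~$\cK_j$, the space~$H_1(D_i)$ is the orthogonal sum of the spaces~$H_1(S)$ of its pieces.

The following argument is of the kind used by Antol\'in and Jaikin-Zapirain for~$L^2$-independent subgroups~\cite{AJ}.

\begin{lem}
\label{inert_lem}
For any sheets~$s$ and~$s'$, the rank of~$F_s\cap F_{s'}$ is at most the rank of~$F_{s'}$. Moreover,~$F_s$ is its own normaliser in~$Q$.
\end{lem}

\begin{proof}
For~$g\in Q$, put~$\partial g=1\otimes(g-1)\in\cD\otimes_{\Q Q}I_Q$. Let~$g_1,\dots,g_r$ be a basis of~$F_s$. As~$H_1(F_s;\cD)$ injects into~$H_1(Q;\cD)$, the vectors~$\partial g_l$ are independent over~$\cD$. For~$g\in F_s$, the coordinates of~$\partial g$ are the Fox derivatives of~$g$, which record the path from~$1$ to~$g$ in the Cayley tree.

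Let~$E=F_s\cap F_{s'}$. Choose the basis of~$E$ given by a maximal tree in its Schreier graph. Each basis element crosses, exactly once, an edge of that graph which no other basis element crosses. Distinct cosets~$Eg$ in~$F_s$ lie in distinct cosets~$F_{s'}g$. By Theorem~\ref{ring_thm}(iv), the images of the basis elements under~$\partial$ are therefore independent over~$\cD(F_{s'})$. But they lie in the~$\cD(F_{s'})$-span of the images of a basis of~$F_{s'}$. This proves the first assertion.

Suppose~$g$ normalises~$F_s$, and let~$N=\langle F_s,g\rangle$. The dimension of~$H_1(N;\cD)$ is the first~$L^2$-Betti number of~$N$. It equals~$(r-1)/[N:F_s]$ if the index is finite. Otherwise~$N$ is free-by-cyclic and the dimension is zero. Since~$H_1(F_s;\cD)$ has dimension~$r-1>0$ and injects into~$H_1(N;\cD)$, we get~$N=F_s$.
\end{proof}

\begin{prop}
\label{pA_prop}
Let~$S$ be a pseudo-Anosov piece of one of the braids. There is a pseudo-Anosov piece~$S'$ of the other braid such that~$\Gamma_S$ and~$\Gamma_{S'}$ are conjugate in~$G$. The conjugation is induced by an orientation-preserving homeomorphism~$S\to S'$ that intertwines the~$k$-th powers of the braids up to isotopy and takes each boundary curve to one enclosing the same block.
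\end{prop}

\begin{proof}
Let~$\Lambda$ be the kernel of~$H_1(D_0;\cD)\oplus H_1(D_1;\cD)\to H_1(Q;\cD)$. We view it as a space of cycles on the graphs dual to the triangulations of the pieces, and put~$\cL=\cH\cap\cU(Q)\Lambda$. This subspace is closed and~$G$-invariant. By Proposition~\ref{graph_prop}, both projections~$\cL\to\cH_i$ are injective with dense image. By Theorem~\ref{ring_thm}(i), the orthogonal projections~$P$ and~$p_i$ of the space of~$\ell^2$-chains onto~$\cL$ and~$\cH_i$ are matrices over~$\cD$. So is the injective operator~$Pp_iP+1-P$, whose determinant is then positive by Theorem~\ref{ring_thm}(iii). Thus Proposition~\ref{rigidity_prop} applies.

Let~$s$ be a sheet of type~$S$, and let~$s'$ be the sheet provided by that proposition, of type~$S'$. Choose~$g\in\Gamma_s\cap\Gamma_{s'}$ outside~$Q$. The group~$E=F_s\cap F_{s'}$ is normalised by~$g$, and its rank is at most that of~$F_s$ by Lemma~\ref{inert_lem}. By Lemma~\ref{subgroup_lem}, it has finite index in~$F_s$. A proper subgroup of finite index would have larger rank, so~$F_s=E\le F_{s'}$.

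If~$S'$ were periodic, then~$g$ would act on~$F_{s'}$ as conjugation by an element of~$F_{s'}$ that normalises~$F_s$. A nontrivial finitely generated subgroup of a free group has finite index in its normaliser. So a power of~$g$ would act on~$F_s$ by an inner automorphism, which is impossible. Hence~$S'$ is pseudo-Anosov, and the argument of the previous paragraph gives~$F_s=F_{s'}$. By Lemma~\ref{inert_lem}, distinct sheets of the same type have distinct stabilisers in~$Q$. It follows that~$S'\neq S$ and that~$\Gamma_s=\Gamma_{s'}$.

We obtain an isomorphism~$\pi_1(S)\to\pi_1(S')$ that intertwines the monodromies. It preserves the peripheral classes, as these are the periodic ones. By the Dehn--Nielsen--Baer theorem, it is induced by a homeomorphism. It also preserves classes in~$H$. By Lemma~\ref{block_lem}, the homeomorphism therefore preserves the blocks and the orientations of the boundary curves, and hence the orientation of the piece. Distinct pieces of one braid do not have the same boundary blocks, so~$S'$ belongs to the other braid.
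\end{proof}

\subsection{The periodic pieces}
A curve of~$\beta_i$ that encloses the block~$B$ sweeps out a torus in the mapping torus of~$\beta_i^k$. The image of its fundamental group in the quotient~$H\times\langle t\rangle$ of~$G$ is generated by~$y_B$ and an element~$(c_i(B),t)$. The class~$c_i(B)\in H$ is defined modulo~$y_B$. It records the linking numbers in~$\beta_i^k$ of a strand in~$B$ with the strands outside~$B$.

\begin{lem}
\label{curve_lem}
The curves of~$\beta_0$ and~$\beta_1$ enclose the same blocks, and~$c_0(B)\equiv c_1(B)$ modulo~$y_B$ for each of them.
\end{lem}

\begin{proof}
For a curve adjacent to a pseudo-Anosov piece, this follows from Proposition~\ref{pA_prop}. For the others we compare signatures.

Take coefficients in the commutative field~$\cK_1$. The isometry~$H_1(D_0)\to H_1(D_1)$ of Proposition~\ref{graph_prop} commutes with~$t$, which now acts linearly. Conjugate subgroups have the same image in~$H_1(Q)$. So the isometry matches the sums of the spaces~$H_1(S)$ over the pseudo-Anosov pieces. It then also matches their orthogonal complements, the sums over the periodic pieces.

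If~$S$ is periodic, a point of~$S$ sweeps out a loop of some class~$(c_S,t)$, and~$t$ acts on~$H_1(S)$ by the scalar~$c_S^{-1}\in H\subset\cK_1$. For each boundary block~$B$ of~$S$, we have~$c_i(B)\equiv c_S$. For two periodic pieces adjacent along~$B$, the classes~$c_S$ differ by a nonzero multiple of~$y_B$.

Fix~$c\in H$. Comparing eigenspaces, the sums of the forms on the periodic pieces with~$c_S=c$ are isometric for the two braids. Specialise them at the character~$\exp(2\pi\sqrt{-1}\,\vartheta)$, for a small generic homomorphism~$\vartheta\colon H\to\mathbb{R}$. By~\cite[Corollary~2.21]{DM}, a piece with outer block~$B$ and inner blocks~$B_1,\dots,B_r$ has signature
\[
\sgn\vartheta(y_{B_1})+\dots+\sgn\vartheta(y_{B_r})-\sgn\vartheta(y_B),
\]
up to a universal sign. By Lemma~\ref{block_lem}, the functions~$\sgn\vartheta(y_B)$ jump across distinct hyperplanes. So each has the same coefficient in the total signatures for the two braids. This coefficient is nonzero exactly when~$B$ is a boundary block of a periodic piece with~$c_S=c$, because no two such pieces are adjacent. The lemma follows.
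\end{proof}

\subsection{Assembling the conjugation}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
By Lemma~\ref{curve_lem}, the pieces of the two braids correspond according to their boundary blocks. By Proposition~\ref{pA_prop}, pseudo-Anosov pieces correspond to pseudo-Anosov pieces. On these, take the homeomorphisms given by that proposition. On the periodic pieces, take any orientation-preserving homeomorphisms that respect the blocks. They glue to a homeomorphism~$D_0\to D_1$ that preserves the labels. Conjugating~$\beta_0$ by it does not change the classes~$c_0(B)$.

After this conjugation,~$\beta_0^k$ and~$\beta_1^k$ have the same curves and are isotopic on every piece. Hence
\[
\beta_0^k=\beta_1^k\prod_BT_B^{\delta_B},
\]
where~$T_B$ is the Dehn twist about the curve enclosing~$B$, and the product runs over the curves with~$|B|\ge2$. For each block~$B'$ enclosed by a curve, it follows that
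\[
c_0(B')-c_1(B')\equiv\pm\sum_{B\supsetneq B'}\delta_B\,y_B\pmod{y_{B'}}.
\]
Suppose that some~$\delta_B$ is nonzero, and choose such a~$B$ maximal under inclusion. Let~$B'$ be an inner block of the piece with outer block~$B$. By Lemma~\ref{curve_lem}, the class~$\delta_By_B$ is then a multiple of~$y_{B'}$, contradicting Lemma~\ref{block_lem}. So~$\beta_0^k=\beta_1^k$, and Theorem~\ref{root_thm} shows that~$\beta_0$ and~$\beta_1$ are conjugate.
\end{proof}

\section{Discussion}
\label{s: discussion}

Ordinary signatures enter the proof only for the periodic pieces. They could not suffice in general, even for positive braids.

\begin{example}
\emph{Let~$\beta$ be a braid whose closure is a noninvertible knot, such as~$8_{17}$, and let~$\beta'$ be the same word read backwards. The two braids are not conjugate, and this remains true after multiplying both by a power of the full twist. We may therefore take them to be positive. The link~$L(\beta')$ is obtained from~$L(\beta)$ by reversing all orientations. So the two links have the same exterior, the same multivariable Alexander polynomial and the same Levine--Tristram signatures. By Theorem~\ref{main_thm}, there is no concordance between them that joins the axes.}
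\end{example}

Removing the axis would require further ideas. The argument of Section~\ref{s: rigidity} does not use that the pieces are planar, and it applies equally to the fibre surface of a positive braid knot. What fails is Lemma~\ref{definite_lem}. In positive genus the intersection form can have isotropic vectors, and the Lagrangian of a concordance need not be a graph. For general fibred knots this really happens, since there are nontrivial fibred ribbon knots. To prove Baker's conjecture along these lines, one would have to derive a substitute for Proposition~\ref{graph_prop} from the positivity of the monodromy.

\end{document}
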